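\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\lec}{\lesssim}
\newcommand{\ain}{a^{\mathrm{in}}}
\newcommand{\aout}{a^{\mathrm{out}}}
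\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Water waves for every Bond number]
{Almost global solvability of the gravity-capillary water wave equations for every Bond number in a periodic domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the lifespan of small periodic gravity-capillary waves on a two-dimensional fluid of infinite depth.
Berti and Delort (2018), and Berti, Maspero and Murgante (2024), proved that waves of size $\e$ exist up to time $\e^{-N}$ for any $N$, provided that the Bond number avoids a set of measure zero.
Their arguments exclude the resonant values, such as those of the Wilton ripples.
For an arbitrary Bond number the known lifespan is $\e^{-2}$, due to Berti, Feola and Franzoi (2021).
Here we reach $\e^{-N}$ for \emph{every} positive Bond number and all small data in an arbitrary Gevrey class.
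If the Bond number is an irrational algebraic number, resonant or not, finite Sobolev regularity suffices.
The proof rests on a divisor bound for resonant frequencies, modelled on the one found by Kishimoto and Yoneda for rotating fluids, which is uniform over number fields of bounded degree.
\end{abstract}

\keywords{Water waves, Wilton ripples, almost global existence, resonance, divisor bound}
\subjclass[2020]{76B45, 35Q35, 37K55, 11D45}
\maketitle

\section{Introduction}

This paper is concerned with the gravity-capillary water wave equations in infinite depth, written in the form of Zakharov \cite{Z} and Craig and Sulem \cite{CS}:
\begin{equation}\label{WW}
\left\{\begin{aligned}
\p_t\eta&=G(\eta)\psi,\\
\p_t\psi&=-b\eta-\frac12\psi_x^2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}
+\p_x\Big(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\Big),
\end{aligned}\right.
\end{equation}
where $x\in\T:=\mathbb{R}/2\pi\Z$.
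The fluid lies below the graph of $\eta(t,\cdot)$, the function $\psi$ is the trace of the velocity potential, and $G(\eta)$ is the Dirichlet-Neumann operator.
Units are chosen so that the period is $2\pi$ and the surface tension is $1$.
The only remaining parameter is the \emph{Bond number} $b>0$, which measures gravity against surface tension.
The system is Hamiltonian, with
\[ H=\frac1{2\pi}\int_\T\Big(\frac12\psi G(\eta)\psi+\frac b2\eta^2+\sqrt{1+\eta_x^2}-1\Big)dx .\]

A linear wave of wave number $k$ oscillates with frequency
\[ \om(k)=\om_b(k):=\sqrt{|k|^3+b|k|}. \]
In 1915 Wilton \cite{W} studied the ripples which appear when a wave travels at the same speed as one of its harmonics.
This happens whenever $b=j\ge2$ is an integer, because then $\om(j)=j\om(1)$.
There are many other resonant values; for instance $\om(1)+\om(2)=\om(3)$ when $b=(\sqrt{171}-5)/2$.

We write $f=\sum_k\hat f(k)e^{ikx}$ and $\langle f\rangle=\hat f(0)$, and we denote by $P_{\le n}$, $P_{>n}$, $P_+$ the projections onto $|k|\le n$, $|k|>n$, $k>0$.
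The mean of $\eta$ is conserved and $\psi$ matters only modulo constants, so both are taken to be mean-zero.
Let $X^s$ be the space of real mean-zero pairs $U=(\eta,\psi)$ with
\[ \|U\|_s:=\|\eta\|_{H^{s+1/2}}+\|\psi\|_{H^s}<\infty .\]

The following almost global existence theorem was proved by Berti and Delort \cite{BD} for even data, and by Berti, Maspero and Murgante in general.
(They also allow finite depth and constant vorticity.)

\begin{thm}[\cite{BMM}]\label{thm:BMM}
There is a null set $\mathcal{E}\subset(0,\infty)$ with the following property.
If $b\notin\mathcal{E}$, $N\ge1$ and $s$ is large enough, then for small $\e$ and $\|U_0\|_s\le\e$ the solution of \eqref{WW} with $U(0)=U_0$ exists for $|t|\le c\e^{-N}$ and satisfies $\|U(t)\|_s\le C\e$.
\end{thm}

The set $\mathcal{E}$ is removed in order to impose quantitative non-resonance conditions of all orders.
These fail at the resonant values of $b$, and also at the values which are too well approximated by resonant ones.
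For such $b$, the best result we know of is that of Berti, Feola and Franzoi.
It will also serve as our local existence theorem.

\begin{thm}[{\cite[Theorem 1.2]{BFF}}]\label{thm:BFF}
For every $b>0$ there is $s_0$ such that, if $s\ge s_0$, $\e$ is small and $\|U_0\|_s\le\e$, then \eqref{WW} has a unique solution $U\in C([-T,T];X^s)$ with $U(0)=U_0$, where $T\ge c\e^{-2}$, and $\|U(t)\|_s\le C\e$.
\end{thm}

Other results without exclusion of parameters also stop at a fixed power: $\e^{-2}$ for pure capillary waves \cite{IT} and $\e^{-3}$ for pure gravity waves \cite{BFP}.
For a three-dimensional fluid, Feola, Montalto and Murgante \cite{FMM} recently reached $\e^{-2}$ for almost every surface tension.
In the opposite direction, Langella, Maspero, Murgante and Terracina \cite{LMMT} showed that resonant values of the vorticity cause growth of Sobolev norms for pure gravity waves.
We refer to \cite{B} for a survey.
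It is thus natural to ask whether any Bond number really has to be excluded from almost global existence.

Our main theorem says that none has to be, if the data belong to a Gevrey class.
From now on we assume $s_0\ge20$.

\begin{thm}\label{main}
Let $b>0$ be arbitrary.
Let $\de,\ga>0$, and let $N\ge1$ and $s\ge s_0$ be integers.
There exists $\e_0>0$ such that for $0<\e\le\e_0$ and any $U_0=(\eta_0,\psi_0)\in X^s$ with
\begin{equation}\label{data}
\|U_0\|_s\le\e,\qquad |\hat\eta_0(k)|+|\hat\psi_0(k)|\le e^{-|k|^\de}\quad(k\neq0),
\end{equation}
the system \eqref{WW} has a unique solution $U\in C([-\e^{-N},\e^{-N}];X^s)$ with $U(0)=U_0$, and
\begin{equation}\label{bound}
\|U(t)\|_s\le\e^{1-\ga},\qquad |t|\le\e^{-N}.
\end{equation}
\end{thm}

\begin{thm}\label{main2}
Let $b>0$ be an irrational algebraic number, and let $\ga,N,s$ be as above.
There exist $s'\ge s$ and $\e_0>0$ such that the conclusion of Theorem~\ref{main} holds whenever $\|U_0\|_{s'}\le\e\le\e_0$.
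\end{thm}

\begin{rem}
Theorem~\ref{main} applies to all small multiples of any analytic or Gevrey profile.
No genericity is required of the data or of $b$.
Compared with Theorem~\ref{thm:BMM}, the price is the extra regularity of the data and the factor $\e^{-\ga}$ in \eqref{bound}.
We do not know whether finite regularity suffices for every $b$; see Section~\ref{sec:limits}.
\end{rem}

We now describe the proof.
Resonances cannot be avoided, so we confine them to a finite set of wave numbers.

\begin{defn}\label{def:closed}
Fix an integer $r\ge3$ and let $\cA\subset\N=\{1,2,\dots\}$.
An \emph{exit sum} of $\cA$ is an expression
\[ \Theta=\sum_{i=1}^j\sigma_i\om(m_i),\qquad j\le r,\quad m_i\in\N,\quad\sigma_i=\pm1, \]
in which $m_i\notin\cA$ for exactly one or two indices $i$, and $\sigma_i=+1$ for these indices.
We say that $\cA$ is \emph{$(r,L)$-closed} if $\cA\subset[1,L]$ and all its exit sums satisfy $|\Theta|\ge L^{-1}$.
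\end{defn}

Nothing is assumed about resonances inside $\cA$, or about those with three or more waves outside $\cA$.
The key estimate is the following.

\begin{lem}\label{lem:key}
Let $b>0$, $r\ge3$ and $\de>0$.
For every sufficiently large $n$ there is an $(r,\exp(n^\de))$-closed set containing $\{1,\dots,n\}$.
\end{lem}

The idea comes from the work of Kishimoto and Yoneda on rotating fluids \cite[Lemma~5.1]{KY}.
They observed that the square roots in a resonance relation must have the same square-free part.
The relation then becomes a factorization of a fixed integer, and the divisor bound counts its solutions.
They also bounded the non-resonant phases from below by multiplying conjugates.
Their counting requires a rational domain, whereas our $b$ is any real number.
However, a single small exit sum forces $b$ to be extremely close to an algebraic number $\be$ of bounded degree and moderate height.
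We then run the argument over $\Q(\be)$, with bounds that do not involve the class group of this field.
The resulting square classes have $n^{o(1)}$ elements, and therefore each of them has a gap which resonances cannot cross.

Given a closed set, a bounded normal form shows that the modes outside $\cA$ stay extremely small in a low norm.
Since \eqref{WW} is quasilinear, the very high frequencies need a separate estimate.

\begin{prop}\label{prop:high}
Let $s\ge20$ be an integer.
There is $\mu_0>0$ with the following property.
Let $U\in C([0,T];X^s)$ solve \eqref{WW} with $\sup_t\|U(t)\|_s\le\mu\le\mu_0$.
Then for all $K\ge1$, $t\in[0,T]$ and $\tilde U\in X^s$ with $\|\tilde U\|_s\le\mu_0$,
\[ \|U(t)\|_s\lec\|U(0)\|_s+\mu^2+\mu(1+T)^{\frac12}K^{-\frac14}+\|\tilde U\|_s+K^s\|U(t)-\tilde U\|_3 .\]
\end{prop}

Several other tools are borrowed.
The reduction of hyperelliptic equations to unit equations is due to Siegel \cite{S}; see \cite{ES} for uniform bounds obtained in this way.
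Near resonances are replaced by exact resonances of nearby frequencies in \cite{GHL}.
Leaving untouched the terms which are cubic in the high modes goes back to Bambusi and Gr\'ebert \cite{BG}, and control of the high modes through their total action appears in \cite{BFG}.
For Proposition~\ref{prop:high} we use arclength coordinates as in \cite{AM} and the equation for the curvature as in \cite{SZ}.
Much finer high-frequency reductions can be found in \cite{BD,BMM}.

Sections~\ref{sec:DN} and \ref{sec:high} are devoted to Proposition~\ref{prop:high}, and Section~\ref{sec:key} to Lemma~\ref{lem:key}.
Theorem~\ref{main} is proved in Section~\ref{sec:NF}, and Theorem~\ref{main2} in the Appendix.

\section{Properties of the Dirichlet-Neumann operator}\label{sec:DN}

Let $s\ge3$ and consider a curve $z(\al)=\al+Z(\al)$, where $Z$ is small in $H^{s+1/2}(\T;\mathbb{C})$.
We call $h:\T\to\mathbb{C}$ \emph{holomorphic} if it is the continuous boundary value, in this parametrization, of a bounded $2\pi$-periodic holomorphic function in the region below the curve.
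For real $f\in H^3$, let $\cH_zf$ be the real mean-zero function for which $f+i\cH_zf$ is holomorphic.
By classical boundary regularity, $\cH_zf\in C^1$, and $h_\al/z_\al$ is holomorphic whenever $h\in H^3$ is.
For the flat curve the operator is $\cH_0=i\operatorname{sgn}D$, and any complex function $h$ satisfies
\begin{equation}\label{flat}
\Im h-\cH_0\Re h=2\Im P_+h+\Im\langle h\rangle .
\end{equation}

\begin{lem}\label{lem:H}
{\rm(i)} For $1\le\sigma\le s$, the operator $\cH_z$ is bounded on $H^\sigma$ and depends real-analytically on $Z\in H^{s+1/2}$ near $0$.

{\rm(ii)} If $h\in H^3$ is holomorphic, then $\|P_+h\|_{H^{s+1/2}}\lec\|h\|_{H^3}$.
Moreover, $\|(\cH_z-\cH_0)f\|_{H^{s+1/2}}\lec\|f\|_{H^3}$.
\end{lem}

\begin{proof}
Put $\zeta=e^{-iz}$ and $\zeta_0=e^{-i\al}$.
A holomorphic $h\in H^1$ extends holomorphically inside the Jordan curve $\zeta(\T)$, so Cauchy's theorem gives
\[ \int_\T\big(h(\al')-h(\al)\big)\frac{\zeta_\al(\al')}{\zeta(\al')-\zeta(\al)}\,d\al'=0 .\]
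With $\zeta_0$ in place of $\zeta$, the integral equals $2\pi iP_+h$, as one checks on exponentials.
The two kernels differ by $\p_{\al'}\log(1+Y)$, where
\[ Y(\al,\al'):=\frac{g(\al')-g(\al)}{\zeta_0(\al')-\zeta_0(\al)},\qquad g:=\zeta-\zeta_0 .\]
Integrating by parts, we obtain
\begin{equation}\label{K}
P_+h=\cK h:=\frac1{2\pi i}\int_\T h_\al(\al')\log\big(1+Y(\cdot,\al')\big)\,d\al' .
\end{equation}
The divided difference of $\zeta_0^k$ is, up to sign, a sum of $|k|$ distinct exponentials $\zeta_0(\al)^{j}\zeta_0(\al')^{j'}$ with $j+j'=k-1$ and $|j|,|j'|\le|k|$.
Hence $\|Y\|_{H^s(\T^2)}\lec\|g\|_{H^{s+1/2}}$.
Since $H^s(\T^2)$ is an algebra, $\cK:H^1\to H^s$ is analytic in $Z$ and has norm $O(\|Z\|_{H^{s+1/2}})$.
By \eqref{flat} and \eqref{K},
\[ \cH_zf-2\Im\cK(i\cH_zf)=\cH_0f+2\Im\cK f, \]
and (i) follows from the Neumann series.

For (ii), apply \eqref{K} to $h_1:=h_\al/z_\al$ to get
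\[ P_+h_\al=[P_+,z_\al]h_1+z_\al\cK h_1 .\]
In the commutator, the output frequency is at most that of $z_\al$ in absolute value.
Thus both terms are $O(\|h\|_{H^3})$ in $H^{s-1/2}$.
The last claim follows by taking $h=f+i\cH_zf$ in \eqref{flat}.
\end{proof}

For the graph $z=x+i\eta(x)$, the Cauchy-Riemann equations give $G(\eta)=-\p_x\cH_z$.
Lemma~\ref{lem:H} with $s=3$ therefore shows that, near the origin,
\begin{equation}\label{analytic}
H:X^3\to\mathbb{R}\quad\text{and its vector field}\quad X_H:X^3\to X^{3/2}\quad\text{are analytic.}
\end{equation}

\section{A priori estimate for the high frequencies}\label{sec:high}

Here we prove Proposition~\ref{prop:high}.
Constants may depend on $s$ and $b$, but not on $K$, $T$ or $\mu$.

\subsection{Equation for the curvature}
Parametrize the surface by
\[ \al=\ell^{-1}\int_0^x\sqrt{1+\eta_x^2}\,dx,\qquad \ell(t):=\big\langle\sqrt{1+\eta_x^2}\big\rangle=1+O(\mu^2), \]
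so that $z_\al=\ell e^{i\theta}$ with $\theta=\arctan\eta_x$.
Let $\varphi$ be $\psi$ regarded as a function of $\al$.
The change of variable is close to the identity in $H^{s+1/2}$, so composition with it and with its inverse is bounded on $H^\sigma$ for $0\le\sigma\le s+\frac12$ (see \cite{IKT}).
Consequently
\begin{equation}\label{equiv}
\|U\|_s\sim\|\theta\|_{H^{s-1/2}}+\|\varphi_\al\|_{H^{s-1}} .
\end{equation}

A prime denotes the arclength derivative $\ell^{-1}\p_\al$, and $\ka=\theta'$ is the curvature.
The complex velocity $v$ on the surface is given by $\bar v=(\varphi+i\cH_z\varphi)_\al/z_\al$; in particular $\bar v$ is holomorphic.
Define real functions $p,q,V$ by
\[ v'=(p+iq)e^{i\theta},\qquad z_t+Vz_\al=v .\]
A dot denotes the material derivative $\p_t+V\p_\al$.
Differentiating $\dot z=v$ in $\al$, we find
\begin{equation}\label{kin}
p=V_\al+\frac{\ell_t}{\ell},\qquad \dot\theta=q,\qquad (f')\dot{}=(\dot f)'-pf',\qquad \dot\ka=q'-p\ka .
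\end{equation}
Thus $\ell_t/\ell=\langle p\rangle$. Also $V=\Re v/\Re z_\al$ at $\al=0$.
By Lemma~\ref{lem:H}, the following functions are $O(\mu)$ in the indicated spaces:
\[ z-\al\in H^{s+\frac12},\quad v,V\in H^{s-1},\quad \ka\in H^{s-\frac32},\quad p,q\in H^{s-2},\quad \dot\ka\in H^{s-3}. \]
We write $f\equiv g$ if $\|f-g\|_{H^{s-5/2}}\lec\mu$.
This is half a derivative better than the regularity of $\dot\ka$.

\begin{lem}\label{lem:curv}
We have $\ddot\ka+6p\dot\ka+\ell^{-3}|D|^3\ka\equiv0$.
\end{lem}

\begin{proof}
Set $\tilde\ka:=\ka-b\Im z$.
By Bernoulli's law, the Eulerian time derivative of the complex potential has real part $\tilde\ka-\frac12|v|^2$ on the surface, up to a constant.
Since $\dot{\bar v}=\p_t\bar v+v\p_z\bar v$ in Eulerian variables, we obtain $\dot v=(\tilde\ka'+iA)e^{i\theta}$ with
\[ A=-\big(\cH_z(\tilde\ka-\tfrac12|v|^2)\big)'-\Im(v\bar v')\in H^{s-\frac52}. \]
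The real and imaginary parts of $(v')\dot{}=(\dot v)'-pv'$, divided by $e^{i\theta}$, read
\begin{equation}\label{pq}
\dot p=\tilde\ka''-\ka A+q^2-p^2,\qquad \dot q=A'+\ka\tilde\ka'-2pq .
\end{equation}
By \eqref{kin}, $\ddot\ka=(\dot q)'-pq'-\ka\dot p-p\dot\ka$.
When \eqref{pq} is inserted, the two terms $\ka\tilde\ka''$ cancel, and
\begin{equation}\label{k1}
\ddot\ka\equiv A''-2p'q-3pq'-p\dot\ka .
\end{equation}

Lemma~\ref{lem:H}\,(ii) allows us to replace $\cH_z$ by $\cH_0$ in $A''$.
Applying \eqref{flat} to $v\bar v'$ then gives
\[ A''\equiv-\ell^{-3}|D|^3\ka-2\Im\big(P_+(v\bar v')\big)'' .\]
We use the paraproduct $T_fg:=\sum_{|j|<|k|/4}\hat f(j)\hat g(k)e^{i(j+k)\al}$, for which $T_f$ commutes with $P_+$.
Modulo terms which are $O(\mu)$ in $H^{s-1/2}$,
\[ P_+(v\bar v')=T_vP_+\bar v'+T_{\bar v'}P_+v=T_{\bar v'}v, \]
because $P_+\bar v$ is $O(\mu)$ in $H^{s+1/2}$ by Lemma~\ref{lem:H}\,(ii).
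Moreover $(T_{\bar v'}v)''\equiv\bar v'v''$ and $\Im(\bar v'v'')\equiv pq'-qp'$.
Hence \eqref{k1} becomes $\ddot\ka\equiv-\ell^{-3}|D|^3\ka-5pq'-p\dot\ka$.
Since $q'\equiv\dot\ka$, the lemma follows.
\end{proof}

Let $\La:=|D|^{3/2}$ and
\[ u:=\ell^{\frac94}\big(\La\ka+i\ell^{\frac32}\dot\ka\big),\qquad w:=\p_\al^{s-3}u .\]
We have $[\La,V]\ka_\al\equiv\frac32V_\al\La\ka$.
Indeed, this follows from Taylor's formula where the frequency of $V$ is less than a quarter of that of $\ka$, and from $V\in H^{s-1}$ elsewhere.
Together with Lemma~\ref{lem:curv} and $p=V_\al+\ell_t/\ell$, it yields
\[ \dot u+i\ell^{-\frac32}\La u+\tfrac{15}4V_\al u-\tfrac94p\bar u\equiv0 .\]
The factor $\ell^{9/4}$ has removed the mean of the coefficient of $u$.
By the Leibniz rule, with $c:=s+\frac34$,
\begin{equation}\label{w}
w_t+Vw_\al+i\ell^{-\frac32}\La w+cV_\al w-\tfrac94p\bar w=\rho,\qquad \|w\|_{L^2}+\|\rho\|_{H^{1/2}}\lec\mu .
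\end{equation}
By \eqref{kin} and \eqref{pq}, the functions $V,p,V_t,p_t$ are $O(\mu)$ in $H^{10}$.

\subsection{Modified energy}
Let $\chi(\xi)=\chi_0(\xi/K)$, where $\chi_0$ is smooth and even, $0\le\chi_0\le1$, $\chi_0=0$ on $[-1,1]$ and $\chi_0=1$ outside $[-2,2]$.
Define
\[ h_0:=(1-2c)\chi-\xi\p_\xi\chi,\qquad h_1:=-\frac{2h_0}{3|\xi|^{1/2}\operatorname{sgn}\xi},\qquad h_2:=\frac{9i\chi}{4|\xi|^{3/2}} .\]
With $(\cdot,\cdot)$ the inner product of $L^2$, set
\[ E_0:=(\chi(D)w,w),\quad E_1:=\ell^{\frac32}\Re(Vh_1(D)w,w),\quad E_2:=\ell^{\frac32}\Re(ph_2(D)\bar w,w). \]

We write $\approx$ for equality of operators modulo $O(K^{-1/2})$ in the norm of $\mathcal{L}(L^2)$.
If $f$ is bounded in $H^8$, then
\begin{gather*}
[\chi(D),f]\p_\al\approx f_\al(\xi\p_\xi\chi)(D),\qquad i[\La,f]h_1(D)\approx-f_\al h_0(D),\\
[\chi(D),f]\approx h_1(D)\approx[h_1(D),f]\p_\al\approx0,\\
h_2(D)\approx[\La,f]h_2(D)\approx\p_\al fh_2(D)\approx h_2(D)f\p_\al\approx0 .
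\end{gather*}
To see this, note that the $j$-th derivatives of $\chi,h_1,h_2$ are $O((K+|\xi|)^{d-j})$ with $d=0,-\frac12,-\frac32$ respectively, and that
\[ |k|^{\frac32}-|l|^{\frac32}=\tfrac32(k-l)|l|^{\frac12}\operatorname{sgn}l+O\big(|k-l|^2|l|^{-\frac12}\big),\qquad l\ne0 .\]
By Taylor's formula, the $(k,l)$ matrix entry of each error is then bounded by $CK^{-1/2}(1+|k-l|)^5|\hat f(k-l)|$, and Schur's test applies.

We differentiate the energies using \eqref{w} and $\|\chi(D)\rho\|_{L^2}\lec K^{-1/2}\mu$.
Modulo $O(K^{-1/2}\mu^2)$, the relations above give
\begin{align*}
\frac{dE_0}{dt}&=\Re(V_\al h_0(D)w,w)+\tfrac92\Re(p\chi(D)\bar w,w),\\
\frac{dE_1}{dt}&=\Re(i[\La,V]h_1(D)w,w)=-\Re(V_\al h_0(D)w,w),\\
\frac{dE_2}{dt}&=\Re(2ip\,h_2(D)\La\bar w,w)=-\tfrac92\Re(p\chi(D)\bar w,w).
\end{align*}
In the second line, the transport term contributes the operator $2VV_\al h_1(D)-V[h_1(D),V]\p_\al\approx0$.
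The computation is justified in integrated form by mollifying $w$, since the Friedrichs commutators tend to zero boundedly in $L^2$.
As $|E_1|+|E_2|\lec K^{-1/2}\mu^2$, we conclude that
\begin{equation}\label{E0}
E_0(t)\lec\|U(0)\|_s^2+(1+T)K^{-\frac12}\mu^2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
By Lemma~\ref{lem:H}\,(i), $\bar v=(\varphi+i\cH_0\varphi)_\al+O(\mu^2)$ in $H^{s-1}$.
Hence $u=\La\theta_\al-i|D|^3\varphi+O(\mu^2)$ in $H^{s-3}$, and
\[ \|P_{>2K}\theta\|_{H^{s-1/2}}+\|P_{>2K}\varphi_\al\|_{H^{s-1}}\lec E_0^{1/2}+\mu^2 .\]
Let $\tilde\theta,\tilde\varphi$ be associated with $\tilde U$.
Both $U$ and $\tilde U$ are bounded in $C^2$, so the definition of $\al$ gives $\|\theta-\tilde\theta\|_{L^\infty}+\|\varphi-\tilde\varphi\|_{L^\infty}\lec\|U-\tilde U\|_3$.
Using \eqref{equiv} for $\tilde U$, we get
\[ \|P_{\le2K}\theta\|_{H^{s-1/2}}+\|P_{\le2K}\varphi_\al\|_{H^{s-1}}\lec\|\tilde U\|_s+K^s\|U-\tilde U\|_3 .\]
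These two bounds, with \eqref{equiv} and \eqref{E0}, prove the proposition.
\end{proof}

\section{The key estimate on resonant frequencies}\label{sec:key}

We use the following facts from number theory.
Write $\nu(M)$ for the number of distinct primes dividing $M$.

\begin{lem}\label{lem:NT}
{\rm(i)} (Divisor bound, \cite[Theorem 315]{HW}.) For every $\de>0$, $2^{\nu(M)}\le\#\{\text{divisors of }M\}\lec_\de M^\de$.

{\rm(ii)} (Evertse \cite{E}.) Let $\F$ be a number field of degree $d$, and let $S$ be a finite set of its places containing the infinite ones.
There are at most $3\cdot7^{d+2\#S}$ elements $x\in\F$ such that $x$ and $1-x$ are both $S$-units.

{\rm(iii)} (Dirichlet.) The group of $S$-units, taken modulo squares, has $2^{\#S}$ elements.

{\rm(iv)} (Kummer theory.) Square roots of elements of $\F^\times$ which are distinct modulo squares are linearly independent over $\F$.
\end{lem}

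Let $\be$ be an algebraic number with $\Re\be>0$, not necessarily real.
Put $\F:=\Q(\be)$ and $\om_\be(m):=\sqrt{m^3+\be m}$, using the principal branch.
The set $\N$ is partitioned into the \emph{square classes}
\[ \cC(m_0):=\{m\in\N\mid\om_\be(m)/\om_\be(m_0)\in\F\}. \]

\begin{lem}\label{lem:count}
Suppose that $\be$ is a root of a nonzero polynomial in $\Z[x]$ of degree at most $d$ whose coefficients are at most $B$ in absolute value.
Then, for $m_0\le B$ and any $\de>0$,
\[ \#\cC(m_0)\le C(d,\de)B^\de .\]
\end{lem}

\begin{proof}
We may assume that the constant term $p_0$ of the polynomial is nonzero.
Let $p_1$ be its leading coefficient.
Then $p_1\be$ and $p_0/\be$ are algebraic integers, and the conjugates of $\be$ have modulus at most $1+B$.
The discriminant $\Delta_\F$ divides that of the minimal polynomial of $p_1\be$.
Hence
\[ M:=\big|2p_0p_1m_0\,\Delta_\F\,N_{\F/\Q}\big(p_1(m_0^2+\be)\big)\big| \]
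is a positive integer with $M\le(2B)^{C(d)}$.
In each field considered below, $S$ consists of the infinite places and the places dividing $M$.
All these fields have degree at most $16d$, so $\#S\le16d(1+\nu(M))$.
The numbers $2$, $\be$, $m_0$ and $m_0^2+\be$ are $S$-units.
We count the elements $m\in\cC(m_0)$ in three stages.

(I) \emph{The square-free part of $m$.}
Let $\mathfrak p$ be a prime of $\F$ lying over a rational prime which divides $m$ but not $M$.
It is unramified, and it does not divide $m^2+\be$.
Since $m(m^2+\be)$ is an $S$-unit times a square in $\F$, the rational prime occurs in $m$ to an even power.
Thus the square-free part $e$ of $m$ divides $M$, and there are at most $2^{\nu(M)}$ choices for $e$.

(II) \emph{A factorization.}
Fix $e$.
Then $\sqrt{2m}$ and $\varrho:=\om_\be(m)/\sqrt m$ belong to the fixed field $\F_1:=\F(\sqrt2,\sqrt e,\om_\be(m_0))$, and
\[ (\varrho+m)(\varrho-m)=\be .\]
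Both factors are $S$-integers, so $\xi:=\varrho+m$ is an $S$-unit of $\F_1$.
By Lemma~\ref{lem:NT}\,(iii), there are at most $2^{\#S}$ choices for its class modulo squares.

(III) \emph{A unit equation.}
Fix this class too, and with it the field $\F_2:=\F_1(\sqrt\xi)$.
The number $x:=\frac12(1+\sqrt{2m}/\sqrt\xi)\in\F_2$ is an $S$-integer, and
\[ x(1-x)=\frac{\xi-2m}{4\xi}=\frac{\be}{4\xi^2}. \]
Hence $x$ and $1-x$ are $S$-units, and Lemma~\ref{lem:NT}\,(ii) bounds the number of possible $x$.
Finally, $x$ determines $\xi^2$, and therefore the positive integer $m=\frac12(\xi-\be/\xi)$.

Altogether $\#\cC(m_0)\le C(d)^{1+\nu(M)}$, and the divisor bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Put $L:=\exp(n^\de)$ and $\la:=(r+1)^2$.
Constants depend only on $b,r,\de$, and $n$ is large.
Since $\om(m)\ge1$ and $\om(m)/\sqrt m$ is increasing,
\begin{equation}\label{gap}
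\om(m')\ge r\om(m)+1\qquad\text{if}\quad m'\ge\la m .
\end{equation}

\emph{Step 1: an algebraic number near $b$.}
If $\{1,\dots,n\}$ is $(r,L)$-closed, we are done.
Otherwise it has an exit sum of modulus less than $L^{-1}$, whose wave numbers are at most $\la n$ by \eqref{gap}.
After collecting equal terms, this sum takes the form $\sum_{i=1}^jc_i\om_b(m_i)$ with distinct $m_i$ and nonzero integers $c_i$.
Here $j\ge1$, because the terms with $m_i>n$ cannot cancel.
The product
\[ P(x):=\prod_{\sigma\in\{\pm1\}^j}\sum_{i=1}^j\sigma_ic_i\sqrt{m_i^3+m_ix} \]
is even in each radical.
It is therefore a polynomial in $\Z[x]$, of degree at most $2^r$ and with coefficients bounded by $n^C$.
No factor vanishes identically, since the branch points $-m_i^2$ are distinct.
So $P\ne0$.
On the other hand, $|P(b)|\le n^CL^{-1}<1$.
Thus $P$ is not constant, and it has a root $\be$ with
\begin{equation}\label{near}
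|b-\be|\le|P(b)|^{2^{-r}}\le L^{-c}.
\end{equation}
In particular $\Re\be>0$, and
\begin{equation}\label{near2}
|\om_b(m)-\om_\be(m)|=\frac{m|b-\be|}{|\om_b(m)+\om_\be(m)|}\le L^{-c}\qquad\text{for all }m\in\N .
\end{equation}

\emph{Step 2: construction of $\cA$.}
Let $\cC$ be a square class for $\be$ which meets $[1,n]$.
By Lemma~\ref{lem:count}, $\#\cC\le n^{\de/2}$.
Hence there is an integer $0\le i(\cC)\le n^{\de/2}$ with
\begin{equation}\label{empty}
\cC\cap\big(\la^{i(\cC)}n,\ \la^{i(\cC)+1}n\big]=\emptyset .
\end{equation}
Let $\cA$ be the union of the sets $\cC\cap[1,\la^{i(\cC)}n]$ over these classes.
Then $\{1,\dots,n\}\subset\cA\subset[1,L_1]$, where $L_1:=\la^{n^{\de/2}}n=L^{o(1)}$.

\emph{Step 3: $\cA$ is closed.}
Suppose that an exit sum $\Theta_b$ of $\cA$ satisfies $|\Theta_b|<L^{-1}$.
By \eqref{gap}, its wave numbers are at most $\la L_1$.
Let $\Theta_\be$ be the same sum formed with $\om_\be$.
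By \eqref{near2}, $|\Theta_\be|\le L^{-1}+rL^{-c}$.
If $p_1$ is the leading coefficient of $P$, then $p_1\Theta_\be$ is an algebraic integer of degree at most $4^r$ whose conjugates are bounded by $L_1^C$.
If it were nonzero, taking the norm would give $|\Theta_\be|\ge L_1^{-C}=L^{-o(1)}$, which is impossible.
Therefore $\Theta_\be=0$.

By Lemma~\ref{lem:NT}\,(iv), the terms of $\Theta_\be$ belonging to any one square class add up to zero.
Consider the class $\cC$ of a wave number which occurs in the sum and is not in $\cA$.
The terms from $\cC\setminus\cA$ carry the sign $+$.
Either $\cC\cap\cA$ is empty, or by \eqref{empty} every element of $\cC\setminus\cA$ exceeds $\la$ times every element of $\cC\cap\cA$.
In both cases the partial sum over $\cC$, formed with $\om_b$, is at least $1$, by \eqref{gap}.
This contradicts \eqref{near2}.
\end{proof}

\section{Normal form and conclusion}\label{sec:NF}

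We identify $U$ with the sequence
\[ a_k:=\frac1{\sqrt2}\Big(\sqrt{\frac{\om(k)}{|k|}}\,\hat\eta(k)+i\sqrt{\frac{|k|}{\om(k)}}\,\hat\psi(k)\Big),\qquad k\neq0, \]
and for sequences we use the equivalent norm $\|a\|_\sigma=\||k|^{\sigma+1/4}a_k\|_{\ell^2}$ on $X^\sigma$.
The system becomes $\p_ta_k=-i\p H/\p\bar a_k$, and the quadratic part of $H$ is $H_2=\sum\om(k)|a_k|^2$.
Write $a_k^+=a_k$ and $a_k^-=\bar a_k$.
By translation invariance, only the monomials
\begin{equation}\label{mono}
a_{k_1}^{\sigma_1}\cdots a_{k_j}^{\sigma_j},\qquad \sigma_1k_1+\dots+\sigma_jk_j=0,
\end{equation}
occur in $H$.
Given $\cA$, we split $a=\ain+\aout$ according to whether $|k|\in\cA$ or not.
Analytic maps are extended to the complexified spaces, and exponents $C$ depend only on $r,s,b$.

\begin{lem}\label{lem:NF}
Let $\cA$ be $(r,L)$-closed with $L\ge2$.
There is a symplectic map $\Phi$, commuting with translations, with the following properties.

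{\rm(i)} For $\sigma\in\{\frac32,3,s\}$, the maps $\Phi^{\pm1}$ are analytic and $2$-Lipschitz on the ball of radius $L^{-C}$ in $X^\sigma$, and $\|\Phi^{\pm1}(a)-a\|_\sigma\le L^C\|a\|_\sigma^2$.

{\rm(ii)} If $U$ solves \eqref{WW} with $\|U\|_s\le L^{-C}$, then $a=\Phi^{-1}(U)$ satisfies
\[ \Big|\frac d{dt}\|\aout\|_{\ell^2}^2\Big|\le L^C\big(\|\aout\|_3^3+\|a\|_3^r\|\aout\|_{\ell^2}\big). \]
\end{lem}

\begin{proof}
Call \eqref{mono} an \emph{exit monomial} if it has exactly one factor from $\aout$, or exactly two such factors and they have the same sign $\sigma_i$.
For $j\le r$, its phase $\Theta=\sum\sigma_i\om(k_i)$ is an exit sum up to sign.
We remove these monomials successively for $j=3,\dots,r$.

Suppose that the current Hamiltonian has no exit monomials of degree less than $j$, and that its vector field is analytic and bounded from a ball of radius $L^{-C}$ in $X^3$ into $X^{3/2}$.
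For $j=3$ this is \eqref{analytic}.
Consider an exit monomial of degree $j$, and let $|k_1|$ be its largest wave number outside $\cA$.
By Cauchy's estimate for the $k_1$ component of the vector field, its coefficient is at most
\[ L^C|k_1|^{-\frac74}\prod_{i\ge2}|k_i|^{\frac{13}4}\le L^C|k_1|^{\frac32}. \]
If $|k_1|\ge4(r+1)^2L$, then $|\Theta|\ge\frac12\om(k_1)$, and otherwise $|\Theta|\ge L^{-1}$.
In both cases $|\Theta|\ge L^{-C}|k_1|^{3/2}$.

The Poisson bracket with $H_2$ multiplies \eqref{mono} by $\pm i\Theta$.
Hence there is a real polynomial $F_j$, made of exit monomials with coefficients bounded by $L^C$, whose time-one flow $\Phi_j$ cancels the exit monomials of degree $j$ and leaves lower degrees unchanged.
Let us check that this flow is well defined.
The polynomial $F_j$ is a sum of at most $L^C$ terms.
Each term is a monomial in $\ain$ multiplied by one of
\[ c\,a_l,\qquad \sum_kc_ka_ka_{l-k}\qquad(|l|\le rL,\quad|c|,|c_k|\le L^C), \]
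or by a complex conjugate of these.
Its vector field is therefore a bounded polynomial map of $X^\sigma$ into itself, with norm at most $L^C$, for $\sigma=\frac32,3,s$.
So $\Phi_j^{\pm1}$ satisfy (i), with Lipschitz constants as close to $1$ as we wish after shrinking the ball.
In particular $d\Phi_j$ is boundedly invertible on $X^{3/2}$, and the transformed vector field satisfies the induction hypothesis for $j+1$.

Set $\Phi:=\Phi_3\circ\dots\circ\Phi_r$.
Then $H\circ\Phi=H_2+W+R$, where $W$ is a polynomial without exit monomials and $\|X_R(a)\|_{3/2}\le L^C\|a\|_3^r$.
The part of $H_2+W$ of degree at most two in $\aout$ is invariant under $\aout\mapsto e^{i\vartheta}\aout$.
It thus Poisson commutes with $\|\aout\|_{\ell^2}^2$.
The rest of $W$ contributes at most $L^C\|\aout\|_3^3$ to the derivative in (ii), and $R$ gives the last term.
\end{proof}

\begin{prop}\label{prop:final}
Let $s\ge s_0$ and $N\ge1$ be integers, and let $0<\ga\le\frac14$.
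Put $Q:=4s(N+2)$ and $r:=3Q$.
There is $c_0>0$ such that the following holds for small $\e$.
Suppose that
\[ \|U_0\|_s\le\e,\qquad\|P_{>n}U_0\|_3\le\e^r \]
for some $n\in\N$, and that $\{1,\dots,rn\}$ is contained in an $(r,L)$-closed set $\cA$ with $L\le\e^{-c_0}$.
Then the solution exists for $|t|\le\e^{-N}$ and satisfies \eqref{bound}.
\end{prop}

\begin{proof}
Choose $c_0$ so that all the powers $L^C$ below are at most $\e^{-\ga/4}$.
By time reversal we may take $t\ge0$.
Assume that $\|U(t)\|_s\le\mu:=\e^{1-\ga}$ on $[0,T]$, where $T\le\e^{-N}$.
By Theorem~\ref{thm:BFF} and continuity, it suffices to improve this bound to $\mu/2$.

Let $a:=\Phi^{-1}(U)$ and $y:=\|\aout\|_{\ell^2}$, so that $\|a\|_s\lec\mu$.
Since $\Phi^{-1}$ commutes with translations, its Taylor polynomial of degree $r$ maps $P_{\le n}U_0$ to a sequence supported in $|k|\le rn$.
This sequence has no component outside $\cA$, and hence $y(0)\lec L^C\e^r$.

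As $s\ge20$, interpolation gives $\|\aout\|_3\le y^{5/6}\|a\|_s^{1/6}\le y^{5/6}$.
So long as $y\le\e^Q$, Lemma~\ref{lem:NF}\,(ii) implies
\[ \Big|\frac{dy^2}{dt}\Big|\le\e^{-1}\big(\e^{\frac52Q}+\e^{\frac r2+Q}\big)=2\e^{\frac52Q-1}\le2\e^{2Q+N+1}. \]
It follows that $y\le\e^Q$ on the whole of $[0,T]$.

For $\ain$ we only use conservation of energy.
By \eqref{analytic}, $H=H_2+O(\|U\|_3^3)$, so $H_2(U(t))\lec\e^2+\mu^3\lec\e^2$.
Also $\|a-U\|_3\lec L^C\mu^2\le\e$.
Therefore $\|a\|_{\ell^2}\lec\e$ and $\|\ain\|_s\lec L^{s+1}\e$.
The function $\tilde U:=\Phi(\ain(t))$ thus satisfies
\[ \|\tilde U\|_s\lec L^{s+1}\e,\qquad\|U(t)-\tilde U\|_3\lec\e^{\frac56Q}. \]
We apply Proposition~\ref{prop:high} with $K:=\e^{-2(N+2)}$.
Since $(1+T)^{1/2}K^{-1/4}\lec\e$ and $K^s=\e^{-Q/2}$, we obtain
\[ \|U(t)\|_s\lec\e+\mu^2+L^{s+1}\e+\e^{Q/3}\lec\e^{1-\ga/4}. \]
For small $\e$ this gives $\|U(t)\|_s\le\mu/2$.
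\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $\ga\le\frac14$.
Let $r$ be as in Proposition~\ref{prop:final}, and put $n:=\lceil(2r\log\frac1\e)^{1/\de}\rceil$.
By \eqref{data}, $\|P_{>n}U_0\|_3\le\e^r$ for small $\e$.
Lemma~\ref{lem:key}, applied with $rn$ and $\de/2$, provides an $(r,L)$-closed set containing $\{1,\dots,rn\}$, where
\[ L=\exp\big((rn)^{\de/2}\big)\le\exp\Big(C\sqrt{\log\tfrac1\e}\Big)\le\e^{-c_0}. \]
Proposition~\ref{prop:final} now applies.
\end{proof}

\section{Appendix}

\subsection{Irrational algebraic Bond numbers}
For these numbers the key estimate holds with a polynomial bound.

\begin{lem}\label{lem:alg}
Let $b>0$ be an irrational algebraic number and $r\ge3$.
There is $C=C(b,r)$ such that, for large $n$, some $(r,n^C)$-closed set contains $\{1,\dots,n\}$.
\end{lem}

\begin{proof}
We use the square classes for $\be=b$.
It suffices to achieve \eqref{empty} with $i(\cC)\le C(b,r)$.
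Indeed, the set $\cA$ of Step 2 then lies in $[1,Cn]$, and the last paragraph of Step 3 shows that no exit sum vanishes.
An exit sum is then either at least $1$ by \eqref{gap}, or has wave numbers $O(n)$, in which case taking the norm bounds its modulus below by $n^{-C}$.

(I) \emph{$b$ has degree at least three.}
We show that $\#\cC(m_0)\le C(b)$ for all $m_0$.
Let $b_1,b_2,b_3$ be distinct conjugates of $b$, and put $\varrho_i:=\sqrt{m^2+b_i}$ for $m\in\cC(m_0)$.
By conjugation, $m(m^2+b_i)$ is $m_0(m_0^2+b_i)$ times a square in $\Q(b_i)$.
Hence the ratios $\varrho_i/\varrho_j$ lie in a field of degree at most $C(b)$ which is independent of $m$.
Let $S$ consist of the infinite places of this field and of those at which some $b_i$ is not integral or some $b_i-b_j$ with $i\ne j$ is not a unit.
Then $\#S\le C(b)$.
Since $(\varrho_i-\varrho_j)(\varrho_i+\varrho_j)=b_i-b_j$, both
\[ x:=\frac{\varrho_1-\varrho_2}{\varrho_1-\varrho_3}\qquad\text{and}\qquad1-x=\frac{\varrho_2-\varrho_3}{\varrho_1-\varrho_3} \]
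are $S$-units.
By Lemma~\ref{lem:NT}\,(ii), $x$ takes at most $C(b)$ values.
With $\tau:=\varrho_1-\varrho_3$ we have
\[ 2\varrho_1=\tau+\frac{b_1-b_3}{\tau}=x\tau+\frac{b_1-b_2}{x\tau}. \]
So $x$ determines $\tau^2$, then $\varrho_1^2$, and then $m$.

(II) \emph{$b$ has degree two.}
Write $b=c\pm\sqrt\Delta$ with $c,\Delta\in\Q$ and $\Delta>0$.
We show that only finitely many pairs $m<m'\le\la^2m$ lie in a common class.
For large $n$ we can then take $i(\cC)\in\{0,1\}$.
Let $m$ be large, and put $Y:=m^2+c$ and $Y':=m'^2+c$.
Taking norms gives $(Y^2-\Delta)(Y'^2-\Delta)=J^2$, where $J>0$ is rational with bounded denominator.
The number
\[ \tau:=YY'-\Delta-J=\frac{\Delta(Y-Y')^2}{YY'-\Delta+J} \]
is positive and bounded, and has bounded denominator.
It therefore takes finitely many values.
Eliminating $J$, we find
\[ \big(\Delta Y'-(\Delta+\tau)Y\big)^2=(\tau^2+2\tau\Delta)\big((m^2+c)^2-\Delta\big). \]
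The right-hand side is a quartic polynomial in $m$ with simple roots.
By Siegel's theorem \cite{S}, a rational polynomial with at least three simple roots takes square values at only finitely many integers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Assume $\ga\le\frac14$, and let $r,c_0$ be as in Proposition~\ref{prop:final}.
For $n:=\lceil\e^{-r/(s'-3)}\rceil$ we have $\|P_{>n}U_0\|_3\le\e^r$.
If $s'$ is large enough, Lemma~\ref{lem:alg} gives a closed set containing $\{1,\dots,rn\}$ with $L=(rn)^C\le\e^{-c_0}$.
\end{proof}

\subsection{Limitations of the method}\label{sec:limits}
Gevrey regularity is needed only because the gap \eqref{empty} is located by counting.
For rational $b$, a bound on the largest element of $\cC(m_0)$ which is polynomial in $m_0$ would extend Lemma~\ref{lem:alg}, and hence Theorem~\ref{main2}.
The $abc$ conjecture predicts such a bound, but we cannot prove it.

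The assumption $b>0$ is essential in Lemma~\ref{lem:count}: for $b=0$ all perfect squares belong to a single class.
Infinite depth is used through the algebraic form of $\om$.
Our argument therefore says nothing about pure capillary waves or about finite depth.

\end{document}
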